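\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\DD}{\mathbb D}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Computing skeleta via projections]{Computing skeleta of Berkovich spaces\\ in singly exponential time via projections}
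\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{tropical geometry, Berkovich spaces, dual complexes, computer algebra.}

\begin{abstract}
The Berkovich space of a variety is the limit of all its tropicalisations. We show that, over $\CC((t))$, its homotopy type can be computed in deterministic singly exponential time, for affine and projective varieties of any dimension and with any singularities. The algorithm rests on a new skeleton, built from discriminants of coordinate projections which are never iterated. As an application, we compute the homotopy types of dual complexes of degenerations and of isolated singularities within the same time, without computing a resolution.
\end{abstract}

\maketitle

\section{Introduction}

A tropical variety records the valuations of the solutions of a polynomial system in one choice of coordinates. It depends heavily on that choice: the same elliptic curve may tropicalise to a graph with a cycle or to a tree. The coordinate-free object behind it is the Berkovich space $X^\an$, which is the inverse limit of all tropicalisations of $X$ \cite{Pay09}. By a theorem of Hrushovski and Loeser \cite{HL16}, it deformation retracts onto a finite complex, called a skeleton. If $X$ is smooth and projective over $\CC((t))$, then $X^\an$ has the homotopy type of the dual complex of any simple normal crossing (snc) model \cite{Thu07,NX16}.

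G\"orlach, Ren and Zhang \cite{GRZ22} showed that zero-dimensional tropical varieties can be assembled efficiently from the Newton polygons of their projections. For curves, projections lead to algorithms for the skeleton itself, see for instance \cite{Hel20}. In higher dimension there are two standard routes to a skeleton, and both are expensive. The first is resolution of singularities, for which \cite{BGMW11} gives a bound in a Grzegorczyk class that grows with the dimension. The second is the construction of \cite{HL16}, which fibres in curves repeatedly. It comes without bounds, and taking discriminants of discriminants in this way squares the degree at each step. The bounds on Betti numbers in \cite{BP21} control the dependence on the number of polynomials, but not on their degree or on the dimension.

In this paper, we compute a finite simplicial complex homotopy equivalent to $X^\an$ in singly exponential time. If $X$ is given by $r$ polynomials in $\ZZ[t,x_1,\dots,x_n]$ of degree at most $d$ with coefficients of at most $H$ bits, our algorithm takes $H^{O(1)}2^{(n+r+\log d)^{O(1)}}$ bit operations (Theorem~\ref{thm:main}). We know of no published singly exponential bound even for the size of such a complex. Exponential size cannot be avoided, as $X$ may consist of $d^n$ points.

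The main point is a structure theorem (Theorem~\ref{thm:skeleton}). For each $k$ we form a polynomial $\Delta_k(x_1,\dots,x_k)$ from discriminants of the projection onto the first $k$ coordinates. It is computed from the input alone, and not from $\Delta_{k+1},\dots,\Delta_n$. We prove that the preimage of the standard skeleton $\RR^n$ of the torus under $(\Delta_1,\dots,\Delta_n)$ already carries the whole homotopy type. This preimage is an $n$-parameter family of zero-dimensional problems, and we read it off from a single Newton polytope.

Ducros \cite{Duc12} proved that such preimages are piecewise linear. Using only the critical values of the input is the idea of Canny's roadmaps \cite{Can88}, which control connectedness of real sets. To control the full homotopy type we combine two further ideas. The first, from \cite{dFKX17,MN15,NX16}, is that the topology is concentrated where pluricanonical forms are largest. The second is the Higgs bundle construction of Viehweg and Zuo \cite{VZ01}, from which we derive a maximum principle for these forms. Both are used only in the proofs. They require residue characteristic zero, so we make no claim about the $p$-adic fields used in the experiments of \cite{GRZ22}.

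Section~\ref{sec:background} fixes notation. Section~\ref{sec:forms} treats pluricanonical forms, and Section~\ref{sec:skeleton} proves the structure theorem. Section~\ref{sec:algorithm} contains the algorithm, whose running time is bounded in Section~\ref{sec:complexity}.

\section{Background}\label{sec:background}

We refer to \cite{Ber90} for Berkovich spaces and to \cite{KM98} for the terminology of birational geometry.

\begin{convention}
Let $K=\CC((t))$, with valuation $\nu(t)=1$ and $|\cdot|=\exp(-\nu)$. All valuations are real-valued, trivial on $\CC$, and satisfy $\nu(t)=1$. A \emph{radius} is an element of $|t|^\QQ$. We fix non-zero polynomials $f_1,\dots,f_s\in\CC[t,x_1,\dots,x_n]$ of total degree at most $d$, with $f_i=x_i$ for $i\le n$. For $w\in\RR^k$, the \emph{Gauss point} $\nu_w\in(\Aff_K^k)^\an$ is the monomial valuation with weights $w$.
\end{convention}

\begin{definition}
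The \emph{tropicalisation map} is
\[ \trop\colon(\Aff^n_K)^\an\to(\RR\cup\{\infty\})^s,\qquad \xi\mapsto\big(\nu(f_1(\xi)),\dots,\nu(f_s(\xi))\big). \]
A \emph{box} is a set $B=\prod_j[\alpha_j,\beta_j]$ with $\alpha_j\in\QQ$ and $\beta_j\in\QQ\cup\{\infty\}$.
\end{definition}

The preimage of a box is compact. By \cite[Theorem 14.2.1]{HL16}, every subset of the analytification of a quasi-projective variety that is defined by finitely many conditions $|f|\le|g|$, combined in any Boolean way, has the homotopy type of a compact polyhedron. Since we also need infinite intersections of such sets, we use the following notion from shape theory.

\begin{definition}
An inclusion $A\subseteq X$ of compact Hausdorff spaces is an \emph{equivalence} if, for every compact polyhedron $P$ and every cube $I^k$, $k\ge0$, each continuous map $(A\times I^k)\cup(X\times\partial I^k)\to P$ extends to $X\times I^k$.
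\end{definition}

By Borsuk's homotopy extension theorem, $\mathrm{Map}(X,P)\to\mathrm{Map}(A,P)$ is a Serre fibration, and the definition asks that it be a weak equivalence. Hence equivalences satisfy two-out-of-three, and an inclusion which is a homotopy equivalence is an equivalence. By Yoneda's lemma, the converse holds if $A$ and $X$ have the homotopy types of compact polyhedra.

\begin{lemma}\label{lem:shape}
In the following, all spaces are compact Hausdorff.
\begin{enumerate}
\item If $X_1\cap X_2\subseteq X_2$ is an equivalence, then so is $X_1\subseteq X_1\cup X_2$.
\item If $A\cap Z\subseteq Z$ is an equivalence for $Z=X_1$, $X_2$ and $X_1\cap X_2$, then it is one for $Z=X_1\cup X_2$.
\item If $A_i\subseteq X_i$ is a downward directed family of equivalences, then $\bigcap A_i\subseteq\bigcap X_i$ is an equivalence.
\item If $\pi\colon X\to\RR^r$ is continuous and $A\subseteq X$ is an equivalence on every fibre of $\pi$, then it is an equivalence.
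\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. Part (2) holds because $\mathrm{Map}(-,P)$ turns unions into homotopy pullbacks. For the rest, recall that a map from a closed set to $P$ extends to a neighbourhood. In (3), that neighbourhood contains $(A_i\times I^k)\cup(X_i\times\partial I^k)$ for some $i$, and we extend from there.

For (4), induction reduces us to $r=1$. Let a map be given on $Y=(A\times I^k)\cup(X\times\partial I^k)$. It extends over each fibre, hence over a neighbourhood of that fibre. So we can cover $\pi(X)$ by consecutive intervals $[a_{i-1},a_i]$ with an extension $\varphi_i$ over each. By the hypothesis for $k+1$, the maps $\varphi_i$ and $\varphi_{i+1}$ are homotopic over $a_i$ relative to $Y$. Going from left to right, we use homotopy extension to change $\varphi_{i+1}$, relative to $Y$, so that it agrees with $\varphi_i$ over $a_i$.
\end{proof}

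Next we recall the weight function of \cite{MN15}, in the multiplicative form of \cite{Tem16}.

\begin{definition}
A valued field $F$ is \emph{geometric} if it is algebraic over some $\CC(t,b_1,\dots,b_r)$ carrying the monomial valuation with $\nu(b_i)=0$. A \emph{divisorial point} of an $N$-dimensional integral $F$-variety $Y$ is a valuation $\xi$ on $F(Y)$, extending that of $F$, for which there are $u_1,\dots,u_N\in F(Y)$ of absolute value $1$ whose residues are algebraically independent over the residue field of $F$. For a rational $m$-canonical form we set
\[ \big\|h\cdot(\dlog u_1\wedge\dots\wedge\dlog u_N)^{\otimes m}\big\|(\xi):=|h(\xi)|^{1/m}. \]
\end{definition}

The field $(F(Y),\xi)$ is again geometric. Since $\overline{\CC(b_1,\dots,b_r)}\cong\CC$ as abstract fields, every algebraically closed geometric field is isomorphic to $\overline{\CC(t)}$ as a valued field. Any finite amount of data over it is thus defined over the function field of a pointed complex curve. We refer to varieties over this curve as \emph{models}.

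\begin{lemma}\label{lem:norm}
The norm does not depend on the choice of the $u_i$, and:
\begin{enumerate}
\item $\|\dlog g_1\wedge\dots\wedge\dlog g_N\|\le1$ for all $g_i\in F(Y)^*$.
\item Divisorial points lift and restrict, with the same norms, along algebraic extensions of $F$ and along dominant generically finite maps.
\item Let $Y\to Z$ be dominant and let $\xi$ be a valuation on $F(Y)$ with restriction $\eta$ to $F(Z)$. Then $\xi$ is divisorial if and only if $\eta$ is divisorial and $\xi$ is divisorial over $(F(Z),\eta)$. In that case $\|\omega'\otimes\omega''\|(\xi)=\|\omega'\|(\eta)\,\|\omega''\|(\xi)$ for $m$-canonical forms $\omega'$ on $Z$ and $\omega''$ on the generic fibre.
\item Let $\mathcal Y$ be a normal model with reduced special fibre $E$, such that $(\mathcal Y,E)$ is log canonical. Suppose that, near the centre of $\xi$, the form $\omega\otimes(\dlog t)^{\otimes m}$ is $g$ times a generator of $m(K_{\mathcal Y}+E)$. Then $\|\omega\|(\xi)\le|g(\xi)|^{1/m}$, with equality if $\xi$ has log discrepancy zero.
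\end{enumerate}
\end{lemma}

\begin{proof}
The assertions on divisorial points follow by counting transcendence degrees. For the others we may work with finitely generated fields. Then $\xi$ is a multiple of the order of vanishing along a prime divisor $G$ on a smooth complex variety. In characteristic zero, the wedge of $\dlog t$, the $\dlog b_i$ and the $\dlog u_i$ generates the top forms with logarithmic poles along $G$ at its generic point. This gives the independence and (1), and (4) becomes the definition of log discrepancy. For (2) and (3), choose the $u_i$ compatibly.
\end{proof}

\section{Pluricanonical forms on smooth families}\label{sec:forms}

In this section, we show that a pluricanonical form on a smooth family over an annulus is largest over the boundary, and we explain why this has topological consequences. We start over $\CC$.

Let $z\colon X\to U$ be a smooth projective morphism of relative dimension $N$ onto a Zariski open subset of $\CC^*$, with $X$ connected, and let $\Omega\ne0$ be a regular $m$-canonical form on $X$. Let $\pi\colon Z\to X$ be a projective resolution of the cyclic cover
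\[ \big\{v\in K_{X/U}\;\big|\;v^{\otimes m}=\Omega/(\dlog z)^{\otimes m}\big\}, \]
and let $T\subseteq U$ be the finite set of critical values of $Z\to U$. Let $\mu$ be the push-forward of the measure $|\Omega|^{2/m}$ along $\log|z|\colon X\to\RR$.

\begin{lemma}\label{lem:complex}
Suppose that $r_1-r_0\ge2$ and that $U$ contains $\{r_0-2\le\log|z|\le r_1+2\}$. Then
\[ \mu[r_0+1,r_1-1]\le C\,(r_1-r_0)^{2N+1}\big(\mu[r_0-1,r_0+1]+\mu[r_1-1,r_1+1]\big), \]
where $C$ depends only on $N$, on $\#T$ and on the $N$-th Betti number of a general fibre of $Z\to U$.
\end{lemma}

\begin{proof}
Over $U\setminus T$, the primitive cohomology of the fibres $Z_z$ in degree $N$ is a polarised variation of Hodge structure. Let $\theta$ be its Higgs field, evaluated on $z\partial_z$. The tautological section $v$ of $\pi^*K_{X/U}$ gives a holomorphic section $\sigma$ of the bundle $H^{N,0}$. Let $A_q(z)$ be the squared Hodge norm of $\theta^q\sigma\in H^{N-q,q}$, and let $\bar A_q(r)$ be its mean over the circle $\log|z|=r$. Then $A_{N+1}=0$, and $\bar A_0$ is a constant multiple of the density of $\mu$. By Griffiths' formula \cite{Gri70}, the curvature of a Hodge bundle on a vector $\tau$ is $\|\theta\tau\|^2-\|\theta^*\tau\|^2$. In the coordinate $w=\log z$, this gives
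\begin{equation}\label{eq:curv}
\partial_w\partial_{\bar w}A_q\ge-A_{q+1}\qquad\text{on }U\setminus T.
\end{equation}

We claim that $A_q$ is bounded near each point of $T$. Here we follow \cite{VZ01}. Work over a small disc around that point. The Higgs field is the connecting homomorphism of
\[ 0\to\Omega^{p-1}_{Z/U}\xrightarrow{\ \dlog z\wedge\ }\Omega^p_Z\to\Omega^p_{Z/U}\to0. \]
Consider the same sequence on $X$, twisted by $K_{X/U}^{-1}$. It is exact over the whole disc, because $X\to U$ is smooth. Applying its connecting homomorphisms $q$ times to the section $1$ of $\Omega^N_{X/U}\otimes K_{X/U}^{-1}$ gives a class $\kappa_q\in H^q(\Omega^{N-q}_{X/U}\otimes K_{X/U}^{-1})$. Pulling back and multiplying by $v$ maps the sequence on $X$ to the sequence on $Z$. Therefore $\theta^q\sigma=v\cdot\pi^*\kappa_q$. Choosing a Dolbeault representative of $\kappa_q$, we see that $\theta^q\sigma$ is represented on each smooth fibre by the restriction of one smooth form on the total space $Z$. With respect to a K\"ahler metric on $Z$ in the class of the polarisation, this form is locally bounded and the fibres have constant volume. The Hodge norm of a primitive class is the least $L^2$-norm of a representative, so the claim follows.

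As the $A_q$ are locally bounded and $T$ is finite, \eqref{eq:curv} holds on all of $U$ in the sense of distributions. Hence the functions $\bar A_q$ are continuous on $[r_0-2,r_1+2]$ and satisfy $\bar A_q''\ge-4\bar A_{q+1}$. On a subinterval $[r_0',r_1']$, the function $\bar A_q+2(r-r_0')^2\max\bar A_{q+1}$ is therefore convex, which gives
\begin{equation}\label{eq:step}
\max\bar A_q\le\bar A_q(r_0')+\bar A_q(r_1')+2(r_1'-r_0')^2\max\bar A_{q+1}.
\end{equation}

Put $\delta=1/(2\#T+2)$. The points of $[r_i-1,r_i+1]$ at distance at least $\delta$ from $\log|T|$ form a set of measure at least $1$. Choose $r_i'$ in this set with $\bar A_0(r_i')\le\int_{r_i-1}^{r_i+1}\bar A_0$. By the Schwarz lemma for period maps \cite{GS69}, the operator norm of $\theta$ at the centre of a $w$-disc of radius $\delta$ avoiding $T$ is bounded in terms of $\delta$, the weight and the rank. So $\bar A_q(r_i')\le C'\bar A_0(r_i')$ for all $q$. Applying \eqref{eq:step} for $q=N,\dots,0$ and integrating proves the lemma.
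\end{proof}

We pass to valued fields through the asymptotics of volumes, as in \cite{BJ17}.

\begin{proposition}\label{prop:max}
Let $F$ be an algebraically closed geometric field and let $\rho'<\rho$ be radii. Let $U\subseteq\mathbb G_{m,F}$ be an open set containing every $z\in F$ with $\rho'\le|z|\le\rho$, let $z\colon X\to U$ be smooth and projective, and let $\Omega$ be a regular pluricanonical form on $X$. For every divisorial point $\xi$ of $X$ with $\rho'<|z(\xi)|<\rho$, there is a divisorial point $\zeta$ with $|z(\zeta)|\in\{\rho',\rho\}$ and $\|\Omega\|(\xi)\le\|\Omega\|(\zeta)$.
\end{proposition}

\begin{proof}
We may assume that $X$ is connected, $\Omega\neq0$ and $F=\overline{\CC(t)}$. Construct $Z$ as above over $F$, and descend everything to a pointed curve. After replacing $t$ by a root and rescaling $\nu$, we may assume that $t$ is a local parameter and that $\rho=|t^a|$, $\rho'=|t^{a'}|$ with $a,a'\in\ZZ$. Choose a smooth proper model whose generic fibre is birational to $X$, whose special fibre $\sum e_iE_i$ has snc support and has $\xi$ among its components, and on which $z/t^a$ and $z/t^{a'}$ are morphisms to $\PP^1$. Write $\|\Omega\|(E_i)=\exp(-\kappa_i)$.

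Now specialise $t$ to a small positive real number. At the points missing from $U$, either $z/t^a$ tends to $\infty$ or $z/t^{a'}$ tends to $0$. So Lemma~\ref{lem:complex} applies with $r_0=a'\log t$, $r_1=a\log t$ and a constant independent of $t$.

Consider a point of the special fibre at which $z/t^a$ or $z/t^{a'}$ is finite and non-zero. The components $E_i$ through it satisfy $|z(E_i)|\in\{\rho',\rho\}$, and no horizontal pole of $\Omega$ passes through it. In analytic coordinates with $t=\prod_i y_i^{e_i}$, the form $\Omega\otimes(\dlog t)^{\otimes m}$ is a holomorphic multiple of $\prod_i y_i^{me_i\kappa_i}$ times the $m$-th power of a logarithmic volume form. The mass of $|\Omega|^{2/m}$ on the fibre over $t$ in this chart is thus $O(t^{2\min\kappa_i}|\log t|^{N+1})$. Finitely many such charts account for the right hand side of Lemma~\ref{lem:complex}.

On the other hand, a small chart around a general point of the component $E_j=\xi$ contributes at least a positive constant times $t^{2\kappa_j}$ to the left hand side. Letting $t\to0$ gives $\kappa_j\ge\kappa_i$ for some $i$ with $|z(E_i)|\in\{\rho',\rho\}$.
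\end{proof}

The link to topology is the following affine variant of the main result of \cite{NX16}.

\begin{proposition}\label{prop:mmp}
Let $Y$ be a smooth integral affine variety over $\CC(t)$. Let $V\subseteq Y_K^\an$ be defined by finitely many inequalities $|g_i|\le\rho_i$, where the $g_i$ generate $\mathcal O(Y)$ and the $\rho_i$ are radii. Let $z\in\mathcal O(Y)$ and let $\rho$ be a radius with $|z|\le\rho$ on $V$. Suppose that, for every regular pluricanonical form $\omega\neq0$ on $Y$, any point maximising $\|\omega\|$ among the divisorial points of $V$ has $|z|=\rho$. Then $V\cap\{|z|=\rho\}\subseteq V$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
Replacing $z$ by some $z^e/t^a$, we may assume $\rho=1$. Write $\rho_i^e=|t^{a_i}|$ with integers $e>0$ and $a_i$. Let $\mathcal V$ be the spectrum of the integral closure of $\CC[t,z,g_i^e/t^{a_i}]$ in $\mathcal O(Y)$. It is a normal model of $Y$, and $V$ is the set of points with a centre on $\mathcal V$. After removing finitely many other fibres, $\mathcal V$ is smooth outside $t=0$. Let $\mathcal Y\to\mathcal V$ be a projective resolution which is an isomorphism outside $t=0$ and whose reduced special fibre $E$ is snc. We mark the open subsets $\{z\neq0\}$ by a superscript $\circ$.

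By \cite[Theorem 3.26]{Thu07}, applied as in \cite[\S3.1]{NX16}, the spaces $V$ and $V\cap\{|z|=1\}$ deformation retract onto the dual complex $\mathcal D(E)$ and its subcomplex $\mathcal D(E^\circ)$ respectively. It suffices to show that these two complexes collapse onto the same subcomplex.

The pair $(\mathcal Y,E-\varepsilon\operatorname{div}t)$ is klt for small rational $\varepsilon>0$, and $\mathcal Y\to\mathcal V$ is birational. By \cite{BCHM10}, a $(K_{\mathcal Y}+E)$-minimal model program over $\mathcal V$ therefore ends with a dlt pair $(\mathcal Y',E')$. The divisor $K_{\mathcal Y'}+E'$ is semi-ample by the base point free theorem, as $\mathcal V$ is affine. Since $E$ is the support of a numerically trivial effective divisor, $\mathcal D(E)$ collapses onto $\mathcal D(E')$ by \cite[Corollary 22]{dFKX17}. Here $\mathcal D(E')$ consists of the strata $S$ of $E$ that are never contracted. Equivalently, by \cite[Lemma 3.38]{KM98}, the divisorial point $\xi_S$ obtained by blowing up $S$ has log discrepancy zero on $(\mathcal Y',E')$.

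For such an $S$, choose a global section of some $m(K_{\mathcal Y'}+E')$ which is a generator at the generic point of $S$. It defines a regular pluricanonical form $\omega$ on $Y$. By Lemma~\ref{lem:norm}(4), $\|\omega\|\le1$ at all divisorial points of $V$, with equality at $\xi_S$. Hence $|z(\xi_S)|=1$, which shows $\mathcal D(E')\subseteq\mathcal D(E^\circ)$.

Finally, run a minimal model program for $(\mathcal Y^\circ,E^\circ)$ over $\mathcal V^\circ$. Its result and the restriction of $(\mathcal Y',E')$ to $\mathcal V^\circ$ are minimal models of the same pair, so they have the same discrepancies, by the proof of \cite[Theorem 3.52]{KM98}. The same strata therefore survive, and $\mathcal D(E^\circ)$ collapses onto $\mathcal D(E')$ as well.
\end{proof}

\section{Skeleta via projections}\label{sec:skeleton}

In this section, we define our skeleton and prove that it carries the homotopy type.

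For $a=(a_0,\dots,a_n)$, put $q_a=a_0+\sum_{i=1}^na_ix_i^{d+1}$. Let $1\le k\le n$ and $J=(j_1,\dots,j_r)\in\{1,\dots,s\}^r$ with $1\le r\le n-k+1$. Take $r$ vectors of new variables $\mathbf a=(a^{(1)},\dots,a^{(r)})$. Consider the set of $(t,\mathbf a,x)$ at which the $r$ polynomials $f_{j_l}+q_{a^{(l)}}$ vanish and their Jacobian matrix with respect to $x_{k+1},\dots,x_n$ has rank less than $r$. Its projection to the coordinates $(t,\mathbf a,x_1,\dots,x_k)$ is not dense, by Sard's theorem applied to the constant terms $a_0^{(l)}$. Choose a non-zero polynomial $R_{k,J}(t,\mathbf a,x_1,\dots,x_k)$ vanishing on this projection.

\begin{definition}\label{def:skeleton}
Expand each $R_{k,J}$ in the monomials of $\mathbf a$. Let $\Delta_k\in\CC[t,x_1,\dots,x_k]$ be the product of $x_k$ and of all non-zero coefficients obtained in this way, for all $J$. The \emph{projection skeleton} $\Sigma\subseteq(\Aff^n_K)^\an$ is the preimage of $\{\nu_w\mid w\in\RR^n\}$ under $\Delta=(\Delta_1,\dots,\Delta_n)$.
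\end{definition}

For $v\in\QQ_{>0}^n$, let $\Sigma_k(v)\subseteq(\Aff_K^k)^\an$ be the preimage under $(\Delta_1,\dots,\Delta_k)$ of the Gauss points with $|w_i|\le v_i$ for all $i\le k$. This triangular map is dominant, and it is finite over a dense open set, which contains all Gauss points. Hence $\Sigma_k(v)$ is compact, consists of valuations on the function field, and has finite fibres over $\RR^k$.

We will shrink $\trop^{-1}(B)$ onto $\Sigma$ one coordinate at a time, by removing discs. For the next two lemmas, fix a box $B$, an index $k$, a finite extension $M$ of $\CC(t,x_1,\dots,x_{k-1})$, an element $c\in M$ and a radius $\rho$. Put $z=x_k-c$ and $N=n-k$. Choose $\gamma_\infty\in\QQ$ such that $\gamma_\infty+(d+1)\alpha_i$ exceeds all finite endpoints of $B$ for all $i\le n$. Let $\Gamma$ consist of $\gamma_\infty$ and these endpoints.

\begin{definition}
For each $J$, write $R_{k,J}=z^{\mu_J}\sum_{i\ge0}R_{J}^{(i)}z^i$ with $R_J^{(i)}\in M[\mathbf a]$ and $R_J^{(0)}\ne0$. A valuation $\eta$ on $M$ is \emph{admissible} for $(c,\rho)$ if
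\[ |R_J^{(i)}|\,\rho^i<|R_J^{(0)}|\qquad\text{for all $J$ and all }i>0 \]
in every monomial extension of $\eta$ to $M[\mathbf a]$ with weights in $\Gamma$. We denote by $W_\eta$ the subset $\{\trop\in B,\ |z|\le\rho\}$ of the analytic affine space with coordinates $z,x_{k+1},\dots,x_n$ over the completion of $(M,\eta)$.
\end{definition}

\begin{lemma}\label{lem:boundary}
Suppose that $\eta$ is admissible and $(M,\eta)$ is geometric. Let $\omega\ne0$ be an $m$-canonical form on $\Aff^{N+1}_M$ which is regular outside the zeros of the $f_j$ with $\beta_j<\infty$. If $\xi$ maximises $\|\omega\|$ among the divisorial points of $W_\eta$, then $|z(\xi)|=\rho$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:norm}(2) we may work over an algebraic closure $F$ of $M$. We may assume that $m$ is even and $\|\omega\|(\xi)=1$. The plan is to encode the inequalities defining $W_\eta$ as poles along generic divisors, and then to apply Proposition~\ref{prop:max}.

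\emph{Step 1: a global bound.} Put
\[ \varphi=\prod_j\min\big(1,|t^{\alpha_j}/f_j|\big)\prod_{\beta_j<\infty}\min\big(1,|f_j/t^{\beta_j}|\big). \]
We claim that, for all large integers $\ell$, there is a constant $C$ with
\begin{equation}\label{eq:global}
\|\omega\|\,\varphi^\ell\le\min(1,C|z|)\qquad\text{at all divisorial points with }|z|\le\rho.
\end{equation}
Take a smooth proper model with snc reduced special fibre $E$ on which $z/t^a$, where $|t^a|=\rho$, and all $f_j/t^{\alpha_j}$ and $t^{\beta_j}/f_j$ with $\beta_j<\infty$ are morphisms to $\PP^1$. Let $\Phi$ be the sum of their polar divisors. All horizontal poles of $\omega$ lie in $\Phi$, and each component of $E$ outside $\Phi$ is a divisorial point of $W_\eta$. For large $\ell$, the form $\omega\otimes(\dlog t)^{\otimes m}$ therefore has poles bounded by $m(E+\ell\Phi)$ near $E$. Lemma~\ref{lem:norm}(4) gives the bound $1$. For the other bound, write $\omega=h\,(dz\wedge dx_{k+1}\wedge\dots\wedge dx_n)^{\otimes m}$. Lemma~\ref{lem:norm}(1) gives $\|\omega\|\le|h|^{1/m}|z\,x_{k+1}\cdots x_n|$. For large $\ell$ the product $|h|^{1/m}|x_{k+1}\cdots x_n|\varphi^\ell$ is bounded on $\{|z|\le\rho\}$, because the $x_i$ are among the $f_j$.

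\emph{Step 2: generic poles.} List each finite endpoint of $B$ exactly $2\ell$ times, with index $\iota$. For the entry $\gamma\in\{\alpha_j,\beta_j\}$ with index $\iota$, take new variables $b_{\iota,0},\dots,b_{\iota,n}$ and set
\[ G_\iota=f_j+t^\gamma b_{\iota,0}+t^{\gamma_\infty}\sum_{i=1}^nb_{\iota,i}x_i^{d+1}. \]
Set $H_\iota=t^{\alpha_j}$ if the entry is a lower endpoint, and $H_\iota=f_j$ if it is an upper one. Give $F'=F(b)$ the monomial valuation with weights $0$, and consider on $\Aff^{N+1}_{F'}$ the form
\[ \Omega=\omega\cdot\Big(z^{-1}\prod_\iota H_\iota/G_\iota\Big)^{m/2}. \]

Let $\zeta'$ be a divisorial point over $F'$ with $|z|\le\rho$, and let $\zeta$ be its restriction to $\Aff^{N+1}_F$. Write $[G_\iota]$ for the largest absolute value at $\zeta$ of a coefficient of $G_\iota$, viewed as an affine-linear function of $b$. Let $db$ be the wedge of all $db_{\iota,i}$. Computing the norm of $\omega\otimes(db)^{\otimes m}$ in two ways by Lemma~\ref{lem:norm}(3) gives $\|\omega\|(\zeta')=\|\omega\|(\zeta)\cdot\|db\|(\zeta')$, where the last norm is taken relative to $\zeta$.

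If $|G_\iota(\zeta')|<[G_\iota]$, then $[G_\iota]$ is attained by the coefficient of some $b_{\iota,i}$, and we may use $G_\iota$ as a coordinate instead of $b_{\iota,i}$. By Lemma~\ref{lem:norm}(1),
\[ \|db\|(\zeta')\le\prod_\iota\frac{|G_\iota(\zeta')|}{[G_\iota]}\le\prod_\iota\Big(\frac{|G_\iota(\zeta')|}{[G_\iota]}\Big)^{1/2}. \]
As $[G_\iota]\ge\max(|f_j|,|t^\gamma|)$, we obtain from \eqref{eq:global} that
\begin{equation}\label{eq:upper}
\|\Omega\|(\zeta')\le\|\omega\|(\zeta)\,\varphi(\zeta)^\ell\,|z|^{-1/2}\le\min\big(|z|^{-1/2},C|z|^{1/2}\big).
\end{equation}
Let $\xi'$ be the monomial extension of $\xi$ in the variables $b$. Since $\xi\in W_\eta$, the choice of $\gamma_\infty$ gives $|G_\iota(\xi')|=|H_\iota(\xi)|$. Hence
\begin{equation}\label{eq:lower}
\|\Omega\|(\xi')=|z(\xi)|^{-1/2}.
\end{equation}

\emph{Step 3: a smooth family.} For each value of $z$, the $G_\iota$ define hypersurfaces of degree $d+1$ in $\PP^N$. On the hyperplane at infinity they restrict to generic members of a base point free linear system, so they meet transversally there. Now let $z\in\overline{F'}$ with $0<|z|\le\rho$. By admissibility, no $R_{k,J}$ vanishes at $z$ and the coefficients of at most $N+1$ distinct $G_\iota$. So the hypersurfaces also meet transversally in $\Aff^N$, and no $N+1$ of them have a common point. They thus form a relative snc divisor over an open set $U\subseteq\mathbb G_m$ containing all $z$ with $0<|z|\le\rho$.

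Take $\ell>N$, so that at each point some $G_\iota$ does not vanish. Let $X\to\PP^N\times U$ be the normal cover obtained by adjoining all $\sqrt{G_\iota/G_{\iota'}}$. \'Etale locally it extracts square roots of coordinates on the fibres, so $X\to U$ is smooth and projective. For large $\ell$, the factors $H_\iota$ cancel the poles of $\omega$ in affine space. Moreover $\Omega$ has no pole at infinity, as $\deg H_\iota<\deg G_\iota$ when $N>0$. The remaining poles have order $m/2$ along the $G_\iota$, so $\Omega$ is regular on $X$.

Suppose that $|z(\xi)|<\rho$. By \eqref{eq:lower} we have $\|\Omega\|(\xi')>\rho^{-1/2}$. By \eqref{eq:upper} we have $\|\Omega\|\le\rho^{-1/2}$ over $|z|=\rho$, and also over $|z|=\rho'$ for small $\rho'$. This contradicts Proposition~\ref{prop:max}.
\end{proof}

\begin{lemma}\label{lem:disc}
For every admissible $\eta$, the inclusion $W_\eta\cap\{|z|=\rho\}\subseteq W_\eta$ is an equivalence.
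\end{lemma}

\begin{proof}
Choose a smooth affine $\CC(t)$-variety $S$ with function field $M$ on which $x_1,\dots,x_{k-1}$, $c$ and the coefficients of all $R_J^{(i)}$ are regular. The point $\eta\in S_K^\an$ is the intersection of a directed family of compact sets $O=\{\rho_i'\le|g_i|\le\rho_i\}$, where the $g_i$ are finitely many non-zero generators of $\mathcal O(S)$ and $\rho_i',\rho_i$ are radii. Admissibility is given by finitely many strict inequalities, so we may assume that these hold on every $O$. Put
\[ W_O=\{\trop\in B,\ |z|\le\rho,\ \text{image in }S_K^\an\text{ lies in }O\}\subseteq(S\times\Aff^{N+1})_K^\an. \]
This is a set of the kind considered in Proposition~\ref{prop:mmp}, where $Y$ is obtained from $S\times\Aff^{N+1}$ by inverting the $g_i$ and the $f_j$ with $\beta_j<\infty$.

Let a regular pluricanonical form on $Y$ attain its maximum over $W_O$ at the divisorial point $\xi$, and let $\eta'\in O$ be the image of $\xi$. Divide the form by the corresponding power of $dx_1\wedge\dots\wedge dx_{k-1}$. By Lemma~\ref{lem:norm}(3), the field $(M,\eta')$ is geometric and $\xi$ maximises the norm of the resulting relative form on $W_{\eta'}$. Lemma~\ref{lem:boundary} gives $|z(\xi)|=\rho$. So $W_O\cap\{|z|=\rho\}\subseteq W_O$ is a homotopy equivalence by Proposition~\ref{prop:mmp}. We conclude by Lemma~\ref{lem:shape}(3).
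\end{proof}

In the next proof we use that $\Sigma$ is a finite polyhedral complex on whose cells $\trop$ and $\nu(\Delta)$ are affine. This is shown independently in Proposition~\ref{prop:cells} and Lemma~\ref{lem:separate}.

\begin{theorem}\label{thm:skeleton}
Let $V$ be the preimage under $\trop$ of a finite union of boxes. Then the inclusion $\Sigma\cap V\subseteq V$ is a homotopy equivalence.
\end{theorem}

\begin{proof}
First let $V=\trop^{-1}(B)$ for a single box. Let $V_k\subseteq V$ be the set of points whose projection onto the first $k$ coordinates lies in $\Sigma_k(v)$, so that $V_0=V$. We claim that, for fixed $v_1,\dots,v_{k-1}$ and all sufficiently large $v_k$, the inclusion $V_k\subseteq V_{k-1}$ is an equivalence.

Let $\widetilde M$ be a splitting field of $\Delta_k$ over $\CC(t,x_1,\dots,x_{k-1})$. The absolute value of any $g\in\widetilde M^*$ is bounded above and away from zero on the valuations lying over $\Sigma_{k-1}(v)$. Indeed, the coefficients of the minimal polynomials of $g$ and $1/g$ have continuous absolute values on this compact set. So there is a radius $\varepsilon$ such that, for all these valuations, distinct roots of $\Delta_k$ have distance greater than $\varepsilon$, and admissibility holds for $(c,\rho)$ whenever $c$ is a root and $\rho\le\varepsilon$. The leading coefficient of $\Delta_k$ is also bounded away from zero. We may thus take $v_k$ so large that
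\begin{itemize}
\item every $x_k$ with $\nu(\Delta_k)>v_k$ lies within distance $\varepsilon$ of a root, and
\item $\nu(\Delta_k)\ge-v_k$ on $V$.
\end{itemize}

By Lemma~\ref{lem:shape}(4), applied to $(\nu(\Delta_1),\dots,\nu(\Delta_{k-1}))$, it suffices to prove the claim over a single point $\eta\in\Sigma_{k-1}(v)$. Let $F$ be its completed residue field. Over the completed algebraic closure of $F$, the fibre of $\Sigma_k(v)$ is the preimage $\mathcal T$, under the polynomial $\Delta_k$ in $x_k$, of the segment $\{\nu_w\mid|w|\le v_k\}$. The complement of this segment in the disc $\{\nu\ge-v_k\}$ is a disjoint union of open discs, and only the disc $\{\nu>v_k\}$ among them contains $0$. So the complement of $\mathcal T$ in $\{\nu(\Delta_k)\ge-v_k\}$ is a disjoint union of open discs $\DD$. Each of them either contains no root of $\Delta_k$, or has radius at most $\varepsilon$ and contains exactly one.

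The stabiliser of $\DD$ in the Galois group of $F$ defines a finite extension $F_\DD$. By Krasner's lemma, it is the completion of a finite extension $M$ of $\CC(t,x_1,\dots,x_{k-1})$. If $\DD$ contains a root $c$, then $c\in F_\DD$ and we may assume $c\in M$. Otherwise, take the mean of the conjugates over $F_\DD$ of an algebraic point of $\DD$. It lies in $\DD$ because the residue characteristic is zero, so by density $\DD$ contains some $c\in M$.

In both cases the valuation of $M$ is admissible for $(c,\rho)$, for every $\rho$ less than the radius of $\DD$. In the first case this holds by the choice of $\varepsilon$. In the second case, each non-zero coefficient of $R_{k,J}$ with respect to $\mathbf a$ divides $\Delta_k$. It therefore has no zero on $|z|\le\rho$, so its constant term in $z$ strictly dominates its other terms there.

Analytic spaces over $F$ are the Galois quotients of their base changes. So the part of $V_{k-1}$ over $\eta$ and over the image of $\{|x_k-c|\le\rho\}$ is homeomorphic to the corresponding set over $F_\DD$. By Lemmas~\ref{lem:disc} and~\ref{lem:shape}(1), removing the part over $\{|x_k-c|<\rho\}$ is an equivalence. We can do this successively for finitely many Galois orbits of discs $\DD$. The resulting sets form a directed family, whose intersection is the part of $V_k$ over $\eta$. Lemma~\ref{lem:shape}(3) now proves the claim.

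Now let $V$ come from finitely many boxes. Choose $v_1,\dots,v_n$ in turn, large enough for all intersections of these boxes. By the claim and Lemma~\ref{lem:shape}(2), the inclusion $\Sigma_n(v)\cap V\subseteq V$ is an equivalence. It is a homotopy equivalence, since both sides have the homotopy types of compact polyhedra. Every compact subset of $\Sigma\cap V$ lies in $\Sigma_n(v)\cap V$ for some such $v$. Hence $\Sigma\cap V\subseteq V$ is a weak equivalence, and so a homotopy equivalence by Whitehead's theorem.
\end{proof}

\section{Computing skeleta from Newton polytopes}\label{sec:algorithm}

In this section, we turn Theorem~\ref{thm:skeleton} into an algorithm. We first describe the cells of $\Sigma$, and then select those that account for a given variety.

Let $L=\CC(t,x)$ and $L_0=\CC(t,y)$, where $y_k=\Delta_k$. The degree of $L/L_0$ is $D=\prod_k\deg_{x_k}\Delta_k$. The points of $\Sigma$ over $w\in\RR^n$ are the extensions of $\nu_w$ from $L_0$ to $L$. Let $g=(g_1,\dots,g_r)$ be non-zero elements of $\CC[t,x]$ with $g_j=f_j$ for $j\le s$. Let
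\[ \mathcal N_g\in\CC[t,y,u_0,\dots,u_r] \]
be the norm of $u_0+\sum_ju_jg_j$ from $L$ to $L_0$, with denominators cleared. For $p=(w,\lambda)\in\RR^n\times\RR^r$, give $t,y_k,u_0,u_j$ the weights $1,w_k,0,-\lambda_j$, and write $\ini_p$ for the sum of the terms of least weight. The sets $\sigma$ on which $\ini_p\mathcal N_g$ is constant are the relatively open cells of a polyhedral subdivision of $\RR^{n+r}$. We write $\ini_\sigma$ for $\ini_p$ with $p\in\sigma$.

\begin{definition}
A polynomial is \emph{full} if it involves all of $u_0,\dots,u_r$. The list $g$ is \emph{separating} if every full irreducible factor of every $\ini_\sigma\mathcal N_g$ has multiplicity one. In that case, $\mathcal C(g)$ is the polyhedral complex with one copy $(\sigma,Q)$ of $\sigma$ for each full irreducible factor $Q$ of $\ini_\sigma\mathcal N_g$, taken up to scalars. We attach $(\sigma',Q')$ as a face of $(\sigma,Q)$ if $\sigma'$ is a face of $\sigma$ and $Q$ divides $\ini_\sigma Q'$.
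\end{definition}

Since $\ini_\sigma\mathcal N_g=\ini_\sigma\ini_{\sigma'}\mathcal N_g$, the form $\ini_\sigma Q'$ is well defined, and $(\sigma,Q)$ has exactly one face over each face $\sigma'$ of $\sigma$.

\begin{proposition}\label{prop:cells}
If $g$ is separating, then there is a homeomorphism $\Sigma\to\mathcal C(g)$ lifting the map $p(\xi)=\big(\nu(\Delta(\xi)),\nu(g(\xi))\big)$. All cells have dimension at most $n$.
\end{proposition}

\begin{proof}
Fix $w$ and extend $\nu_w$ to $\overline{L_0}$. The associated graded ring is a domain which is algebraic over $\CC[t,y]$. Over it, $\ini_p\mathcal N_g$ is the product of an element of $\CC[t,y]$ and the linear forms $\ini_p(u_0+\sum u_j\tau(g_j))$, where $\tau$ runs over the embeddings $L\to\overline{L_0}$. Such a form is full if and only if the point $\xi\in\Sigma$ induced by $\tau$ has $p(\xi)=p$. In that case it divides a unique irreducible $Q_\xi\in\CC[t,y,u]$, which is a full factor of $\ini_p\mathcal N_g$.

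The factor $Q_\xi$ depends only on $\xi$, by the following description. For $R\in\CC[t,y,u]$, let $R^\sharp\in L[u_1,\dots,u_r]$ be obtained by substituting $u_0=-\sum u_jg_j$. Extend $\xi$ monomially to this ring with weights $-\lambda_j$. Then
\begin{equation}\label{eq:label}
Q_\xi\text{ divides }\ini_{p(\xi)}R\iff\nu(R^\sharp(\xi))>\text{the least $p(\xi)$-weight of a term of }R.
\end{equation}

We show that $\xi\mapsto(p(\xi),Q_\xi)$ is bijective. The linear factors of an irreducible factor $Q$ are conjugate over $\CC(t,y)$, so they all involve the same variables. If $Q$ is full, then so are they, and hence $Q$ is some $Q_\xi$. For injectivity, note that the product of the forms $u_0+\sum u_j\tau(g_j)$ over all $\tau$ inducing $\xi$ has coefficients in the henselisation of $L_0$. The henselisation has the same graded ring as $L_0$, so the initial form of this product is divisible by $Q_\xi$ in $\CC(t,y)[u]$. Two points with the same image would thus give a full factor of multiplicity at least two.

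For continuity, let a net $\xi_i$ converge to $\xi$. We may assume that all $\xi_i$ map into one cell $(\sigma,Q)$. Then $p(\xi)$ lies in a face $\sigma'$ of $\sigma$. For fixed $R$, the right hand side of \eqref{eq:label} is an open condition. Taking $R=Q_\xi$ shows that $Q$ divides $\ini_\sigma Q_\xi$. So $(\sigma',Q_\xi)$ is a face of $(\sigma,Q)$, and the images converge.

Finally, $\Sigma\to\RR^n$ is proper with finite fibres. Our continuous bijection is therefore a homeomorphism, and the cells have dimension at most $n$.
\end{proof}

Next we need a short separating list. Let $\vartheta$ be a linear form in $x$ which generates $L/L_0$, and let $\chi\in\CC[t,y,T]$ be its minimal polynomial with denominators cleared. For $1\le j<D$, put
\[ h_j=(\partial_T^j\chi)(t,\Delta,\vartheta)\in\CC[t,x]\setminus\{0\}, \]
and let $\delta\geq 2$ bound their degrees. Identify the indices $j$ with distinct vectors in $\mathbb F_2^\ell$, where $\ell=\lceil\log_2(D+1)\rceil$. For $A\subseteq\mathbb F_2^\ell$, put $h_A=\prod_{j\in A}h_j$.

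\begin{lemma}\label{lem:separate}
There are $O(n\ell\log(D\delta))$ affine subspaces $A_i\subseteq\mathbb F_2^\ell$ such that $g=(f_1,\dots,f_s,h_{A_1},h_{A_2},\dots)$ is separating.
\end{lemma}

\begin{proof}
To a valuation on $\overline{L_0}$ extending some $\nu_w$ and to two embeddings $\tau\ne\tau'$ of $L$, associate the set
\[ S=\big\{j\;\big|\;|\tau h_j-\tau'h_j|\ge|\tau'h_j|\big\}. \]
It consists of the $j$ for which $\tau h_j$ and $\tau'h_j$ have different initial forms. If $A\cap S$ is a single element, then $\tau h_A$ and $\tau'h_A$ have different initial forms too. So if every such $S$ meets some $A_i$ in a single element, then the full linear forms in the previous proof are pairwise non-proportional, and $g$ is separating.

The set $S$ is not empty, by the following valued version of Thom's lemma. Let $\mu\ge2$ be the number of roots of $\chi$ in the smallest closed disc containing $\tau\vartheta$ and $\tau'\vartheta$. Change $T$ affinely so that these two roots become $0$ and $1$, and scale $\chi$ so that its largest coefficient has absolute value $1$. Its reduction has degree $\mu$. The $(\mu-1)$-st derivative of the reduction has degree one, so it takes different values at $0$ and $1$. Hence $\mu-1\in S$.

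There are at most $(D\delta+1)^{2n}$ different sets $S$, by a variant of the argument of \cite{RBG01}. Choose a witness for each $S$ that occurs. Take $e$ so large that $|t^{-1/e}(\tau h_j-\tau'h_j)|<|\tau'h_j|$ for all $j\notin S$ at the witness of each $S$. Consider the polynomials
\[ G_S(x,x')=\prod_{j\in S}t^{-1/e}\big(h_j(x)-h_j(x')\big)\prod_{j\notin S}h_j(x'). \]
At the point $(\tau x,\tau'x)$ witnessing $S$, the polynomial $G_S$ has strictly larger absolute value than every other $G_{S'}$. Given a non-trivial linear relation over $\CC(t^{1/e})$, evaluating it at the witness of a set with largest coefficient gives a contradiction. So the $G_S$ are linearly independent polynomials of degree at most $D\delta$ in $2n$ variables, and the bound follows.

By the isolation lemma \cite{VV86}, there is a probability distribution on affine subspaces $A$ such that $\#(A\cap S)=1$ has probability at least $1/(8\ell)$ for every non-empty $S$. Independent samples and a union bound finish the proof.
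\end{proof}

\begin{algorithm}[homotopy type via projections]\label{algo:main}\

\noindent\textbf{Input:} Non-zero $f_{n+1},\dots,f_s\in\ZZ[t,x_1,\dots,x_n]$, defining $X\subseteq\Aff_K^n$.

\noindent\textbf{Output:} A finite simplicial complex homotopy equivalent to $X^\an$.
\begin{enumerate}
\item Set $f_i=x_i$ for $i\le n$. Compute $R_{k,J}$ and $\Delta_1,\dots,\Delta_n$ as in Definition~\ref{def:skeleton}, with integer coefficients.
\item Find $\vartheta$ with integer coefficients, and compute $\chi$ and the $h_j$.
\item Run through the tuples of affine subspaces of $\mathbb F_2^\ell$ by increasing length. For each, form $g$ as in Lemma~\ref{lem:separate} and factor all $\ini_\sigma\mathcal N_g$ over $\overline\QQ$. Stop when $g$ is separating.
\item Let $\Pi$ be the poset of cells $(\sigma,Q)$ of $\mathcal C(g)$ such that the recession cone of $\overline\sigma$ contains a vector with $\lambda_1,\dots,\lambda_n\ge0$ and $\lambda_{n+1},\dots,\lambda_s>0$.
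\item \textbf{Return} the order complex of $\Pi$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Correctness of Algorithm~\ref{algo:main}]
Line 3 terminates by Lemma~\ref{lem:separate}. We identify $\Sigma$ with $\mathcal C(g)$ by Proposition~\ref{prop:cells}. For integers $\alpha$ and $\beta$, put
\[ V_{\alpha,\beta}=\trop^{-1}\big([-\alpha,\infty]^n\times[\beta,\infty]^{s-n}\big),\qquad X_\alpha=\bigcap_\beta V_{\alpha,\beta}. \]
Then $X_\alpha$ is the intersection of $X^\an$ with a closed polydisc. Take $\alpha$ so large that every cell meets $\{\lambda_1,\dots,\lambda_n\ge-\alpha\}$. For all sufficiently large $\beta$, the closed cells meeting $V_{\alpha,\beta}$ are exactly those in $\Pi$, and each meets it in a convex set.

By the projection and homotopy lemmas for diagrams of spaces \cite{ZZ93}, $\Sigma\cap V_{\alpha,\beta}$ is then homotopy equivalent to the order complex of $\Pi$, and all inclusions between such sets are homotopy equivalences. By Theorem~\ref{thm:skeleton}, the same is true of the sets $V_{\alpha,\beta}$. By Lemma~\ref{lem:shape}(3), the inclusion $X_\alpha\subseteq V_{\alpha,\beta}$ is an equivalence, hence a homotopy equivalence. So is $X_\alpha\subseteq X_{\alpha'}$ for $\alpha'\ge\alpha$, by two-out-of-three. As every compact subset of $X^\an$ lies in some $X_{\alpha'}$, the inclusion $X_\alpha\subseteq X^\an$ is a weak equivalence, and thus a homotopy equivalence.
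\end{proof}

\begin{example}
The role of the factors $Q$ can be seen on the curve $x_2^2=x_1(x_1-t)(x_1-1)$, whose tropical variety in $\RR^2$ is a tree. To keep the polynomials small, we apply the construction of $\mathcal C(g)$ to the projection $y=x_1$ of the curve itself, with $g=(x_1,x_2)$. The norm is
\[ (u_0+u_1y)^2-u_2^2\,y(y-t)(y-1). \]
For $0<w<1$ and $\lambda=(w,w)$, its initial form splits into the two full factors $u_0+u_1y\pm\sqrt{-1}\,u_2y$. For $w=0$ and $w=1$, the initial forms are
\[ (u_0+u_1y)^2-u_2^2y^2(y-1)\qquad\text{and}\qquad(u_0+u_1y)^2+u_2^2y(y-t), \]
and both are irreducible. So two edges join the same two vertices. They form the cycle of the Berkovich curve, which the tropical variety folds onto a segment.
\end{example}

\section{Complexity}\label{sec:complexity}

In this section, we bound the running time of Algorithm~\ref{algo:main} and derive the consequences for dual complexes.

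\begin{convention}
We call a quantity \emph{polynomial} if it is at most $(s+\log d)^{O(1)}$, and \emph{singly exponential} if its logarithm is polynomial. Recall that $s\ge n$. The input coefficients have at most $H$ bits.
\end{convention}

We rely on two classical algorithms.

\begin{proposition}[\cite{CG84,Chi86}]\label{prop:classical}
Consider $k$ integer polynomials of degree at most $e\ge2$ in $v$ variables, with coefficients of at most $H$ bits.
\begin{enumerate}
\item A coordinate projection of their complex zero set can be described by a quantifier-free formula in $(ke)^{v^{O(1)}}$ polynomials of degree $(ke)^{v^{O(1)}}$, computable in $H^{O(1)}(ke)^{v^{O(1)}}$ bit operations. The bounds on number and degree also hold for complex coefficients.
\item Each of them can be factored over $\overline\QQ$ in $H^{O(1)}e^{v^{O(1)}}$ bit operations, where each factor is given over its own number field.
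\end{enumerate}
\end{proposition}

\begin{theorem}\label{thm:main}
Let $X$ be a closed subvariety of $\Aff_K^n$, of $\mathbb G_{m,K}^n$ or of $\PP_K^{n-1}$, possibly singular or reducible. Suppose that it is defined by $r$ polynomials in $\CC[t,x_1,\dots,x_n]$ of total degree at most $d$, where $d\ge 2$.
\begin{enumerate}
\item $X^\an$ is homotopy equivalent to a simplicial complex with $2^{(n+\log d)^{O(1)}}$ simplices.
\item If the coefficients are integers of at most $H$ bits, then a simplicial complex homotopy equivalent to $X^\an$ can be computed deterministically in $H^{O(1)}2^{(n+r+\log d)^{O(1)}}$ bit operations. So can the integral homology of $X^\an$ and presentations of the fundamental groups of its components.
\end{enumerate}
\end{theorem}

\begin{proof}
First let $X\subseteq\Aff^n_K$, so that $s=n+r$. We go through Algorithm~\ref{algo:main}.

In Line 1 there are at most $n^2s^n$ pairs $(k,J)$. Each requires the projection of a set defined by at most $2^n+n$ polynomials of degree $O(nd)$ in $O(n^2)$ variables. As the projection is not dense, we may take for $R_{k,J}$ the product of the non-zero polynomials in the formula given by Proposition~\ref{prop:classical}(1). Thus each $\Delta_k$ is a product of singly exponentially many polynomials of singly exponential degree. So $\deg\Delta_k$ and $D$ are singly exponential.

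A norm from $L$ to $L_0$ is computed by taking resultants with $\Delta_k-y_k$ in $x_k$, for $k=n,\dots,1$, and dividing by the appropriate power of the leading coefficient each time. Each of these $n$ steps multiplies the degrees and bit sizes of numerator and denominator by a singly exponential factor, which does not depend on the earlier steps. In Line 2, the form $\vartheta=\sum_ki^kx_k$ generates $L/L_0$ for some $1\le i\le nD^2$, which we recognise by the norm of $T-\vartheta$ being squarefree in $T$. Hence $\delta$ is singly exponential and $\ell$ is polynomial.

By Lemma~\ref{lem:separate}, Line 3 only reaches tuples of polynomial length. There are $2^{O(\ell^2)}$ affine subspaces, so it tries singly exponentially many tuples. Each $\mathcal N_g$ has polynomially many variables and singly exponential degree. It therefore has singly exponentially many terms. Its Newton polytope has polynomial dimension, so its faces and the cells $\sigma$ can be listed in singly exponential time by linear programming. The initial forms are factored by Proposition~\ref{prop:classical}(2).

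Line 4 needs one linear program for each cell and one divisibility test for each pair of cells. Each test involves only two number fields, of singly exponential degree. The chains of $\Pi$ have at most $n+1$ elements, so the output has singly exponential size. All bit sizes are bounded by $H^{O(1)}$ times a singly exponential factor. Homology and presentations of fundamental groups take time polynomial in the size of the complex. This proves (2) for affine $X$.

The same construction and degree bounds apply to complex coefficients. Since $X$ is cut out by $n+1$ general $\CC$-linear combinations of its equations, we may take $s\le2n+1$. This gives (1).

A closed subvariety of the torus is closed in $\Aff^{n+1}$. For $X\subseteq\PP^{n-1}$ with affine cone $\widehat X$, we use Jouanolou's trick and replace $X$ by
\[ X'=\Big\{(x,x')\in\widehat X\times\Aff^n\;\Big|\;\sum x_ix_i'=1\Big\}. \]
Over each standard chart, $X'\to X$ is a product with fibre $\mathbb G_m\times\Aff^{n-1}$. For any variety $Y$, the torus action retracts $(Y\times\mathbb G_m\times\Aff^{n-1})^\an$ fibrewise onto $Y^\an\times\RR\times(\RR\cup\{\infty\})^{n-1}$, see \cite[\S6.1]{Ber90}. So $X'^\an\to X^\an$ is a homotopy equivalence over all intersections of charts, and hence a homotopy equivalence.
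\end{proof}

\begin{corollary}
Within the time bound of Theorem~\ref{thm:main}, one can compute from defining equations the homotopy type of
\begin{enumerate}
\item the dual complex of any proper snc model over $\CC[[t]]$ of a smooth projective variety defined over $\QQ(t)$,
\item the dual complex of the exceptional divisor of a log resolution of an isolated singularity $0\in X\subseteq\CC^n$ defined over $\QQ$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the dual complex has the homotopy type of the Berkovich space \cite[\S3.1]{NX16}.

For (2), let $\Lambda=X_K^\an\cap\{\min_i\nu(x_i)=1\}$. Let $\widetilde X\to X$ be a log resolution of the maximal ideal which is an isomorphism over a punctured neighbourhood of $0$, and let $E$ be the reduced fibre over $0$. Thuillier's retraction \cite[Theorem 3.26]{Thu07} for the divisor $(E\times\Aff^1)+(\widetilde X\times\{0\})$ on $\widetilde X\times\Aff^1$ preserves $\min_i\nu(x_i)$ and $\nu(t)$. It therefore retracts $\Lambda$ onto a copy of $\mathcal D(E)$, whose homotopy type does not depend on the resolution \cite{Thu07}.

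The set $\Lambda$ is the intersection over all $\beta$ of the preimages of
\[ \{\min(\lambda_1,\dots,\lambda_n)=1,\ \lambda_{n+1},\dots,\lambda_s\ge\beta\}, \]
which is a finite union of boxes. After subdividing $\mathcal C(g)$ along the hyperplanes $\lambda_i=\lambda_{i'}$ for $i,i'\le n$, each closed cell meets this preimage in a convex set. As in the proof of correctness of Algorithm~\ref{algo:main}, $\Lambda$ is homotopy equivalent to the order complex of the cells that meet it for all $\beta$. These cells are found by linear programming.
\end{proof}

\begin{remark}[Positive residue characteristic]
Algorithm~\ref{algo:main} uses only elimination, Newton polytopes and factorisation, all of which make sense over $\QQ_p$. Its proof of correctness does not carry over. It uses Hodge theory, the minimal model program, and division by integers of valuation zero. Moreover, a wildly ramified \'etale cover of a $p$-adic disc need not split, so critical values alone should not be expected to locate the skeleton. Whether Theorem~\ref{thm:main} holds over $p$-adic fields is left open here.
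\end{remark}

\end{document}
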